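\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\op}{\mathrm{op}}

\begin{document}
\title[Non-uniqueness of Free Product Decompositions]{Non-uniqueness of free product decompositions of factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{AMS subject classification: Primary:\, 46L54; secondary:\, 46L10.}
\thanks{Keywords: Free product, Kurosh theorem, Free group factor, Discrete core, $1$-bounded entropy.}

\begin{abstract}
We construct an icc group $G$ such that $N=L(G)$ is non-amenable and is not a free product of two non-trivial von Neumann algebras, and yet $N\star L(\F_\infty)\cong L(\F_\infty)$. It follows that $N\star N\cong N\star N\star N\cong L(\F_2)$, so that the Kurosh uniqueness theorem fails for factors. We also draw consequences for type III free product factors and their discrete cores.
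\end{abstract}
\maketitle

\section{Introduction}

Ueda \cite{Ue} described the discrete cores of type III free product factors as amalgamated free products, and his description leads to two opposite kinds of results. For hyperfinite algebras and free group factors with almost periodic states, the core is $L(\F_\infty)\,\bar{\otimes}\,B(\ell^2)$ whatever the components are \cite[Theorem 3]{Ue}. When one component is atomic and the other is a type II$_1$ factor $Q$, the centralizer is an infinite free product of amplifications of $Q$ \cite[Proposition 9]{Ue}, and a sufficiently rigid $Q$ can be recovered from it up to amplification. Both results bear on a basic question of the subject: how much does a free product remember of its components?

For groups the answer is Kurosh's theorem: a decomposition into freely indecomposable groups is unique. Counterparts for non-amenable factors were proved by Ozawa \cite{Oz}, Ioana--Peterson--Popa \cite{IPP}, Peterson \cite{Pe}, Chifan--Houdayer \cite{CH}, Houdayer--Ueda \cite{HU} and Drimbe \cite{Dr}, among others. Each of them assumes some property of the components that forces free indecomposability, such as non-primeness, property Gamma or a form of property (T). Houdayer and Ueda explicitly present their class as a practical substitute for the class of all freely indecomposable factors. The purpose of this paper is to show that for the latter class the theorem is false. We construct a non-amenable, freely indecomposable group factor $N=L(G)$ with $N\star L(\F_\infty)\cong L(\F_\infty)$; see Theorem \ref{T1}.

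Firstly, combining this with the recent isomorphism of the free group factors \cite{OA}, we find that the free product of any two or more amplifications of $N$ is $L(\F_2)$. The amplifications are freely indecomposable and mutually non-isomorphic. Thus neither the components nor their number can be recovered. Moreover, every free product of two type II$_1$ factors absorbs $N$. See Corollary \ref{C2}.

Secondly, the phenomenon occurs in type III. Almost periodic free Araki--Woods factors absorb $N$. Free products of $N$ with non-tracial atomic algebras have discrete core $L(\F_\infty)\,\bar{\otimes}\,B(\ell^2)$, although $N$ lies outside the class treated in \cite[Theorem 3]{Ue}. See Corollary \ref{C3}.

Thirdly, the first $\ell^2$-Betti number of $G$ vanishes. Hence the free product rigidity that Alvarez and Gaboriau \cite{AG} proved for such groups in measured group theory has no von Neumann algebraic analogue. See Remark \ref{R4}.

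The basic mechanism comes from \cite{OA}. A trace-preserving flow, driven by conjugates of the logarithm of a Haar unitary, can multiply a long word by that unitary while hardly moving the generators. Shlyakhtenko \cite{Sh26} has adapted it to semicircular algebras and to questions of free absorption and complementation. Our use of it has to be quantitative. We eliminate generators so as to drive the free dimension down to $1$, and we must do so economically enough that the limit has finite $1$-bounded entropy in the sense of Jung \cite{Ju} and Hayes \cite{Ha18}. There is no room for losing a constant factor in any exponent. The new ingredients are a right inverse for an almost square Fox Jacobian, a Sobolev estimate for the flow that is independent of the length of the words, and the use of finite groups to subdivide generators.

In \S2 we state the results and prove them, assuming one proposition. The estimates on the Fox Jacobian are in \S3, and the proposition is proved in \S4. Theorem \ref{T1} does not use the isomorphism theorem of \cite{OA}, but Corollary \ref{C2} and Corollary \ref{C3} (ii) do.

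\section{Main Results}

\subsection{Preliminaries}\label{SS2.1}
All von Neumann algebras have separable preduals. Free products are tracial unless states are mentioned, and $Q^t$ is the $t$-amplification of a type II$_1$ factor $Q$. A factor is \emph{freely indecomposable} if it is not isomorphic to a free product $(M_1,\varphi_1)\star(M_2,\varphi_2)$ with $M_1,M_2\neq\mathbb{C}$ and faithful normal states $\varphi_1,\varphi_2$. We identify the elements of a group with the corresponding unitaries of its von Neumann algebra. We use the following known facts.

\smallskip
(A) One has $R_0\star L(\F_\infty)\cong L(\F_\infty)$ for every hyperfinite tracial $R_0$ \cite{Dy93}, and $L(\F_\infty)^t\cong L(\F_\infty)$ for every $t>0$ (R\u{a}dulescu; see \cite{Dy94}).

\smallskip
(B) For type II$_1$ factors $Q_1,Q_2$ and $0<t<1/\sqrt2$ one has $(Q_1\star Q_2)^t\cong Q_1^t\star Q_2^t\star L(\F_{t^{-2}-1})$ \cite{DR}. Comparing small compressions, one deduces $(Q\star L(\F_\infty))^t\cong Q^t\star L(\F_\infty)$ for every type II$_1$ factor $Q$ and every $t>0$.

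\smallskip
(C) The $1$-bounded entropy $h$ is an isomorphism invariant of tracial von Neumann algebras which can be computed from any generating set \cite{Ju,Ha18}. For a countable group $G$ this reads as follows. Given finite sets $F\subset F'\subset G$ and $\gamma>0$, let $\Omega_k(F',\gamma)$ be the set of maps $\pi:F'\to U(k)$ such that $\|\pi(gg')-\pi(g)\pi(g')\|_2<\gamma$ whenever $g,g',gg'\in F'$, and $|\mathrm{tr}\,\pi(g)|<\gamma$ for $g\neq1$. Let $\mathcal{N}_k(F,\varepsilon;F',\gamma)$ be the least number of maps $F\to U(k)$ needed to approximate every $\pi\!\upharpoonright_F$ within $\varepsilon$ in $\|\cdot\|_2$, up to unitary conjugacy. Then
$$
h(L(G))=\sup_{F,\varepsilon}\ \inf_{F',\gamma}\ \limsup_{k\to\infty}\,k^{-2}\log\mathcal{N}_k(F,\varepsilon;F',\gamma).
$$
One has $h(Q^t)=t^{-2}h(Q)$ for type II$_1$ factors \cite{HJK}. One has $h(Q_1\star Q_2)=\infty$ if $Q_1,Q_2$ are diffuse and Connes embeddable \cite{Ju,Ha18} (see also \cite[\S2]{CIK}). Finally, $h(Q)>0$ for every non-amenable subfactor $Q$ of $L(\F_2)$, by the solution of the Peterson--Thom conjecture \cite{Ha22,BC,BoC}.

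\smallskip
(D) One has $L(\F_r)\cong L(\F_\infty)$ for every $r>1$ \cite{OA}.

\subsection{The main theorem and its consequences}

\begin{theorem}\label{T1}
There is an icc group $G$, which contains $\F_2$ and is an increasing union of finitely generated virtually free groups, such that $N:=L(G)$ has the following properties{\rm:}
\begin{itemize}
\item[(i)] $N\star L(\F_\infty)\cong L(\F_\infty)$.
\item[(ii)] $0<h(N)<\infty$.
\item[(iii)] The factors $N^t$, $t>0$, are freely indecomposable and mutually non-isomorphic.
\end{itemize}
\end{theorem}

The proof is given in \S\S\ref{SS2.3}--\ref{SS2.6}. By (i), (A) and (B) we have
\begin{equation}\label{Eq1}
N^t\star L(\F_\infty)\cong L(\F_\infty),\qquad t>0.
\end{equation}

\begin{corollary}\label{C2}
{\rm(i)} For every $k\geq2$ and all $t_1,\dots,t_k>0$ one has $N^{t_1}\star\cdots\star N^{t_k}\cong L(\F_2)$. In particular, $L(G*G)\cong L(G*G*G)\cong L(\F_2)$.

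{\rm(ii)} For all type II$_1$ factors $Q_1,Q_2$ and every $t>0$ one has $Q_1\star Q_2\cong Q_1\star Q_2\star N^t$.
\end{corollary}
\begin{proof}
By (B) and (D), both $(Q_1\star Q_2)^{1/2}$ and $(Q_1\star Q_2\star L(\F_\infty))^{1/2}$ are isomorphic to $Q_1^{1/2}\star Q_2^{1/2}\star L(\F_\infty)$. Hence $Q_1\star Q_2\cong Q_1\star Q_2\star L(\F_\infty)$. Both assertions now follow from Eq.\eqref{Eq1} and (D).
\end{proof}

\begin{corollary}\label{C3}
{\rm(i)} Let $(T,\varphi)$ be a type III almost periodic free Araki--Woods factor with its free quasi-free state. Then $(T,\varphi)\star(N^t,\tau)\cong(T,\varphi)$ for every $t>0$.

{\rm(ii)} Let $M_1$ be atomic of type I with a non-tracial faithful normal state $\varphi_1$, and let $(M,\varphi)=(M_1,\varphi_1)\star(N,\tau)$. Then $M_\varphi\cong L(\F_\infty)$, and the discrete core of $M$ is $L(\F_\infty)\,\bar{\otimes}\,B(\ell^2)$.
\end{corollary}
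\begin{proof}
The pair $(T,\varphi)$ freely absorbs $(L(\F_\infty),\tau)$ \cite{Sh97}, so (i) follows from Eq.\eqref{Eq1}. In (ii), \cite[Proposition 9]{Ue} says that $M$ is a type III factor and that $M_\varphi$ is the free product of the $N^\gamma$, where $\gamma$ runs over the countably infinite group $\mathrm{Sd}(M)$. Group these components in pairs and apply Corollary \ref{C2} (i). The discrete core is $M_\varphi\,\bar{\otimes}\,B(\ell^2)$ by \cite[\S\S2.2]{Ue}.
\end{proof}

\begin{remark}\label{R4}{\rm
The group $G$ will be the union of groups $G_i$ with $\beta_1^{(2)}(G_i)\leq\rho_i\to0$ (see Lemma \ref{L7}). Hence $\beta_1^{(2)}(G)=0$ by \cite{Ga}. Thus $G$ is measurably freely indecomposable, and $G*G$ is not measure equivalent to a free group \cite{AG}, although $L(G*G)\cong L(\F_2)$. Our $G$ is not finitely generated, and we do not know a finitely generated example.}
\end{remark}

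\subsection{Marked groups and moves}\label{SS2.3}
A \emph{marked group} is given by a finite group $K$, finitely many \emph{letters} $z$, and a subgroup $H_z\leq K$ for each letter:
$$
\Gamma=\langle K,\ z\mid [z,H_z]=1\rangle=\F(\mathcal{X})\rtimes K,\qquad \mathcal{X}=\bigsqcup_z K/H_z .
$$
Here the basis $\mathcal{X}$ of the free group $\F(\mathcal{X})$ consists of the $K$-conjugates of the letters. Each letter is declared \emph{active} or \emph{inert}, and all the active letters have the same subgroup $H$. For $g=f\kappa$ with $f\in\F(\mathcal{X})$ and $\kappa\in K$, let $|g|$ be the number of conjugates of active letters and their inverses in the reduced word $f$. For $y=\sum_g\hat{y}(g)g\in L^2(L(\Gamma))$ we put
$$
\|y\|_\partial^2:=\sum_{g\in\Gamma}|g|\,|\hat{y}(g)|^2\in[0,\infty].
$$

Let $\Gamma$ have active letters $z_1,\dots,z_d$ with $d\geq3$, and let $\ell\geq2$ be an integer. Fix a transposition $\sigma$ and a $3$-cycle $\zeta$ in the symmetric group $\mathfrak{S}_3$. We define two kinds of \emph{moves}.
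\begin{itemize}
\item \emph{Splitting}: $m:=d$, $n:=2m+2$, $H_0:=\{1,\sigma\}$, and $b_1,\dots,b_n$ are new symbols.
\item \emph{Reducing}: $m:=\lfloor(d-1)/2\rfloor$, $n:=d-m$, $H_0:=\{1\}$, and $b_k:=z_{m+k}$ for $1\leq k\leq n$.
\end{itemize}
In both cases
\begin{equation}\label{Eq2}
n\geq|H_0|(m+1).
\end{equation}
Let $B$ be a cyclic group of order $mn\ell$. The move produces a marked group $\Gamma'$ with finite group $K':=K\times\mathfrak{S}_3\times B$. Its active letters are $b_1,\dots,b_n$ and one more letter $s$, all with the subgroup $H':=H\times H_0$. Its inert letters are those of $\Gamma$, with their old subgroups, together with new letters $c_1,\dots,c_m$ with the subgroup $H$.

Partition $B$ into sets $B_{jk}$ of size $\ell$, where $1\leq j\leq m$ and $1\leq k\leq n$. Fix a total order on each $B_j:=\bigcup_kB_{jk}$. For $\nu\in B_{jk}$ put
$$
s_\nu:=(\nu\zeta)s(\nu\zeta)^{-1},\qquad t_\nu:=s_\nu b_ks_\nu^{-1},
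$$
and let $w_j:=\prod_{\nu\in B_j}t_\nu$, the product being taken in increasing order. All these elements commute with $H$. Hence we can define homomorphisms $\iota,\mu:\Gamma\to\Gamma'$ by
$$
\iota(z_j)=w_j,\qquad \mu(z_j)=c_jw_j\qquad(1\leq j\leq m),
$$
both being the identity on $K$ and on the other letters of $\Gamma$. Clearly
\begin{equation}\label{Eq6}
|\iota(g)|\leq3n\ell\,|g|,\qquad|\mu(g)|\leq3n\ell\,|g|\qquad(g\in\Gamma).
\end{equation}

\begin{lemma}\label{L5}
{\rm(i)} The $K$-conjugates of the $w_j$, of the $c_j$, and of the letters of $\Gamma$ other than $z_1,\dots,z_m$ form a free family, in which $w_j$ has stabilizer $H$. In particular, $\iota$ is injective.

{\rm(ii)} The map $\mu$ is injective and $\Gamma'=\mu(\Gamma)*_K\Delta$. Here $\Delta$ is the marked group with finite group $K'$ whose letters are $s$ and, for a splitting move, $b_1,\dots,b_n$.
\end{lemma}
\begin{proof}
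(i) Let $\mathcal{S}$ be the set of $K'$-conjugates of $s$, and $\mathcal{Y}$ the set of $K'$-conjugates of the other letters of $\Gamma'$. The set
\begin{equation}\label{Eq7}
\mathcal{Y}\cup\{s'ys'^{-1}\mid s'\in\mathcal{S},\ y\in\mathcal{Y}\}
\end{equation}
is free, being part of the usual basis of the normal closure of $\mathcal{Y}$. The elements $\kappa s_\nu\kappa^{-1}$ are distinct for distinct pairs $(\kappa H,\nu)\in K/H\times B$. Hence the $\kappa w_j\kappa^{-1}$ are products over mutually disjoint non-empty subsets of the second set in Eq.\eqref{Eq7}. The other elements in question belong to $\mathcal{Y}$.

(ii) The map $c_j\mapsto c_jw_j$, fixing all other generators, is an automorphism of $\Gamma'$ which fixes $\Delta$. After renaming $c_j$ as $z_j$, the presentation of $\Gamma'$ is that of $\Gamma*_K\Delta$.
\end{proof}

Thus $\iota$ and $\mu$ extend to trace-preserving embeddings $L(\Gamma)\to L(\Gamma')$, and both multiply $\|\cdot\|_\partial$ by at most $\sqrt{3n\ell}$. The next proposition says that they are close to each other up to an automorphism of controlled size. It is proved in \S4.

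\begin{proposition}\label{P6}
There is a universal constant $C_0>0$ with the following property. Consider any move, any $\varepsilon>0$, and any finite set $F\subset L(\Gamma)$ on which $\|\cdot\|_\partial$ is finite. Then there is a trace-preserving automorphism $\alpha$ of $L(\Gamma')$, equal to the identity on $K'$, such that $\theta:=\alpha\circ\mu$ satisfies{\rm:}
\begin{itemize}
\item[(i)] $\|\theta(y)\|_\partial\leq\sqrt{3n\ell}\,\exp(C_0n^{11})\,\|y\|_\partial$ for every $y\in L(\Gamma)$.
\item[(ii)] For every $y\in F$, the distance $\|\theta(y)-\iota(y)\|_2$ is at most $\varepsilon$ if the move is splitting, and at most $\varepsilon+8\sqrt{n/\ell}\,\|y\|_\partial$ if it is reducing.
\end{itemize}
\end{proposition}

\subsection{The group $G$}\label{SS2.4}
Start from $\Gamma_1:=\F_3$, with trivial finite group, three active letters and no inert letter. We perform moves $\Gamma_i\to\Gamma_{i+1}$ in \emph{rounds}. Each round consists of $13$ splitting moves followed by $12$ reducing moves. Objects attached to $\Gamma_i$ or to the $i$-th move carry the index $i$. The parameters $\ell_i$ are defined together with numbers $\Lambda_i$ by $\Lambda_1:=1$ and
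$$
\ell_i:=\begin{cases}2&(\text{splitting}),\\ \lceil4^in_i\Lambda_i^2\rceil&(\text{reducing}),\end{cases}
\qquad
\Lambda_{i+1}:=\Lambda_i\sqrt{3n_i\ell_i}\,\exp(C_0n_i^{11}).
$$
Let $G_i\subset\Gamma_i$ be the subgroup generated by $K_i$ and the active letters. Then $\iota_i(G_i)\subset G_{i+1}$, and we define
$$
G:=\varinjlim\,(G_i,\iota_i),\qquad \rho_i:=d_i/|H_i|.
$$

Each $G_i$ is finitely generated and virtually free, and $G\supset\F_3$. Let us check that $G_i$, and hence $G$, is icc. The group $H_i$ is a product of subgroups of order at most $2$ in direct factors $\mathfrak{S}_3$ of $K_i$, so $K_i$ acts faithfully on $K_i/H_i$. An element $f\kappa$ with finite conjugacy class centralizes a finite index subgroup of the free group. By uniqueness of roots it centralizes the whole free group. Then $\kappa$ acts trivially on the abelianization, so $\kappa=1$ and $f=1$.

A reducing move roughly halves $\rho_i$ and doubles $\log\Lambda_i$. The next lemma says that the errors in this balance are summable.

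\begin{lemma}\label{L7}
One has $\rho_i\to0$ and $\sup_i\rho_i\log\Lambda_i<\infty$.
\end{lemma}
\begin{proof}
Let $q=\lceil i/25\rceil$ be the round containing the $i$-th move. Let $r(i)\geq12(q-1)$ be the number of reducing moves before it. A splitting move gives $d_{i+1}=2d_i+3$, and a reducing move gives $d_i/2\leq d_{i+1}\leq d_i/2+2$. Thus $d_{i+1}=2^{\pm1}(1+\epsilon_i)d_i$ with $0\leq\epsilon_i\leq4/d_i$. It follows that $d_i\geq2^{q}$, so $\sum_i\epsilon_i<\infty$. Consequently $d_i$ and $n_i$ are $O(2^q)$. Since $|H_i|$ doubles exactly at the splitting moves, we also get $\rho_i=O(2^{-r(i)})$.

By the definition of $\ell_i$, we have $\log\Lambda_{i+1}\leq\log\Lambda_i+O(2^{11q})$ for a splitting move and $\log\Lambda_{i+1}\leq2\log\Lambda_i+O(2^{11q})$ for a reducing one. In both cases
$$
2^{-r(i+1)}\log\Lambda_{i+1}\leq2^{-r(i)}\log\Lambda_i+O(2^{-q}).
$$
Hence $2^{-r(i)}\log\Lambda_i$ is bounded.
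\end{proof}

\begin{lemma}\label{L8}
One has $h(L(G))<\infty$.
\end{lemma}
\begin{proof}
Fix a finite set $F\subset G$ and $\varepsilon>0$. By Eq.\eqref{Eq6} there is $C>0$ such that, for all large $i$, we have $F\subset G_i$ and $|g|\leq C\Lambda_i^2$ in $G_i$ for all $g\in F$. Fix such an $i$. Let $\lambda_k$ be the representation of $K_i$ on $\mathbb{C}^k$ which is the sum of $\lfloor k/|K_i|\rfloor$ regular representations and a trivial one.

If $F'$ is large, $\gamma$ is small and $k$ is large, then every $\pi\in\Omega_k(F',\gamma)$ is, up to unitary conjugacy, within $\varepsilon/2$ on $F$ of a genuine representation of $G_i$ extending $\lambda_k$. Indeed, a sequence of counterexamples would define a trace-preserving embedding of $L(G_i)$ into a matrix ultraproduct. After a unitary conjugation, its restriction to the finite dimensional algebra $L(K_i)$ is given by $(\lambda_k)_k$. The image of each letter then commutes with $(\lambda_k(H_i))_k$. By averaging and polar decomposition it is represented by unitaries commuting with $\lambda_k(H_i)$, which is a contradiction.

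Such a genuine representation is determined by $d_i$ unitaries $\exp(\ii T)$, where $T=T^*\in\lambda_k(H_i)'$ and $\|T\|\leq\pi$. The self-adjoint part of $\lambda_k(H_i)'$ has real dimension $(1+o(1))k^2/|H_i|$. It suffices to take each $T$ in a net of mesh $\varepsilon/(2C\Lambda_i^2)$ for the operator norm. The standard volume bound gives
$$
\inf_{F',\gamma}\limsup_{k\to\infty}k^{-2}\log\mathcal{N}_k(F,\varepsilon;F',\gamma)\leq\rho_i\log(1+4\pi C\Lambda_i^2/\varepsilon).
$$
Letting $i\to\infty$, we obtain $h(L(G))\leq2\sup_i\rho_i\log\Lambda_i<\infty$ by Lemma \ref{L7}.
\end{proof}

\subsection{The isomorphism}\label{SS2.5}

\begin{lemma}\label{L9}
Let $\Pi_0$ be a countable group. Let $\Pi$ be obtained from it by adjoining countably many generators, each subject only to commuting with some finite subgroup of $\Pi_0$. Then $L(\Pi)\star L(\F_\infty)\cong L(\Pi_0)\star L(\F_\infty)$.
\end{lemma}
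\begin{proof}
We have $\Pi=\F(\mathcal{X})\rtimes\Pi_0$ for a countable $\Pi_0$-set $\mathcal{X}$ with finite stabilizers. Put $\mathcal{K}:=\ell^2_{\mathbb{R}}(\Pi_0\times\mathbb{N})$. Replace each Haar generator by a fixed semicircular function of it which generates the same algebra. This identifies the two algebras in the statement with the crossed products of the free Bogoliubov actions of $\Pi_0$ associated with $\ell^2_{\mathbb{R}}(\mathcal{X})\oplus\mathcal{K}$ and with $\mathcal{K}$, respectively (see \cite{VDN}). Since the stabilizers are finite, $\ell^2_{\mathbb{R}}(\mathcal{X})$ is a subrepresentation of $\mathcal{K}\cong\mathcal{K}^{\oplus\infty}$. Hence the two orthogonal representations are equivalent.
\end{proof}

\begin{proof} (Theorem \ref{T1} (i))
We use an approximate intertwining in the manner of Elliott. Put $M_i:=L(\Gamma_i)$ and enumerate each $\Gamma_i$. We choose $\theta_i=\alpha_i\circ\mu_i:M_i\to M_{i+1}$ recursively. A \emph{descendant} of $g\in\Gamma_j$ in $M_i$ is an element $\phi_{i-1}\circ\cdots\circ\phi_j(g)$, where each $\phi_l$ is $\iota_l$ or $\theta_l$. By Eq.\eqref{Eq6} and Proposition \ref{P6} (i), every such descendant $y$ satisfies $\|y\|_\partial\leq|g|^{1/2}\Lambda_i$. Let $F_i\subset M_i$ be the finite set of all descendants of the first $i$ elements of each of $\Gamma_1,\dots,\Gamma_i$. Choose $\theta_i$ by Proposition \ref{P6} for $F_i$ and $\varepsilon=2^{-i}$. By the choice of $\ell_i$, for every $g\in\Gamma_j$, all large $i$ and every descendant $y\in M_i$ of $g$, we have
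\begin{equation}\label{Eq8}
\|\theta_i(y)-\iota_i(y)\|_2\leq(1+8|g|^{1/2})\,2^{-i}.
\end{equation}

Let $M_\iota$ and $M_\theta$ be the tracial inductive limits of $(M_i,\iota_i)$ and $(M_i,\theta_i)$. Write $\iota_{j,i}$ and $\theta_{j,i}$, $j\leq i\leq\infty$, for the connecting maps. By Eq.\eqref{Eq8} the limit
$$
\Phi(\iota_{j,\infty}(y)):=\lim_{i\to\infty}\theta_{i,\infty}(\iota_{j,i}(y))
$$
exists in $\|\cdot\|_2$ for $y\in\Gamma_j$. By density it exists for every $y\in M_j$. It defines a trace-preserving embedding $\Phi:M_\iota\to M_\theta$. For $g\in\Gamma_j$ and $y_i:=\theta_{j,i}(g)$, Eq.\eqref{Eq8} also gives, for large $i$,
$$
\|\Phi(\iota_{i,\infty}(y_i))-\theta_{j,\infty}(g)\|_2\leq(1+8|g|^{1/2})\sum_{l\geq i}2^{-l}.
$$
Hence $\Phi$ is surjective, and $M_\iota\cong M_\theta$.

The group $\varinjlim(\Gamma_i,\iota_i)$ is obtained from $G$ by adjoining all the inert letters. Lemma \ref{L9} therefore gives $M_\iota\star L(\F_\infty)\cong N\star L(\F_\infty)$.

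To identify $M_\theta$, put $\Pi_1:=\Gamma_1$ and $\Pi_{i+1}:=\Pi_i*_{K_i}\Delta_i$. Let $\psi_1$ be the identity of $M_1$. Suppose that $\psi_i:L(\Pi_i)\to M_i$ is a trace-preserving isomorphism which is the identity on $K_i$. By Lemma \ref{L5} (ii),
$$
\psi_{i+1}:=\alpha_i\circ\big((\mu_i\circ\psi_i)\star_{L(K_i)}\mathrm{id}_{L(\Delta_i)}\big)
$$
is a trace-preserving isomorphism $L(\Pi_{i+1})\to M_{i+1}$. It is the identity on $K_{i+1}$ and extends $\theta_i\circ\psi_i$. Thus $M_\theta\cong L(\bigcup_i\Pi_i)$. The group $\bigcup_i\Pi_i$ is obtained from the locally finite group $K_\infty:=\bigcup_iK_i$ by adjoining letters as in Lemma \ref{L9}. By that lemma and (A),
$$
N\star L(\F_\infty)\cong M_\theta\star L(\F_\infty)\cong L(K_\infty)\star L(\F_\infty)\cong L(\F_\infty).\qedhere
$$
\end{proof}

\subsection{Free indecomposability}\label{SS2.6}
The next lemma is a routine consequence of known facts.

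\begin{lemma}\label{L10}
A Connes embeddable type II$_1$ factor $Q$ with $h(Q)<\infty$ is freely indecomposable.
\end{lemma}
\begin{proof}
Suppose that $Q=M_1\star M_2$ with $M_1,M_2\neq\mathbb{C}$. The states are tracial by \cite[Theorem 4.1]{Ue11}. By (C) it suffices to find a corner of $Q$ that is a free product of two diffuse algebras. If both $M_i$ are atomic, then $Q$ is an interpolated free group factor \cite{Dy93}, and a suitable corner is $L(\F_k)$ with $k\in\{2,3,\dots,\infty\}$.

If $M_1z$ is diffuse for a central projection $z\neq0$, then \cite[Theorem 1.2]{Dy93} gives $zQz=M_1z\star zQ_0z$, where $Q_0=(\mathbb{C}z\oplus M_1z^\perp)\star M_2$ and $zQ_0z\neq\mathbb{C}$. So we may assume that $M_1$ is diffuse. If $M_2$ has a diffuse direct summand, the same formula with the roles exchanged gives the required corner, because $Q_0\supset M_1$ is then diffuse.

It remains to treat atomic $M_2$. Choose a finite dimensional abelian $D\subset M_1$ with atoms so small that $D\star M_2$ is an interpolated free group factor \cite{Dy93}. By \cite{Dy94} we can write $D\star M_2=R\vee\{e_tx_te_t\}''$. Here $R$ is a hyperfinite type II$_1$ factor, the $e_t\in R$ are non-zero projections, and $(x_t)$ is a semicircular family free from $R$. After a unitary conjugation we may assume that $D\subset R$. Then $Q=M_1\star_D(D\star M_2)$ is generated by $M_1\star_DR$ and the $e_tx_te_t$, with $(x_t)$ free from $M_1\star_DR$. Fix $t$, and let $Q_1$ be generated by all of these except $e_tx_te_t$. Then $e_tQe_t=e_tQ_1e_t\star W^*(e_tx_te_t)$, and both components are diffuse.
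\end{proof}

\begin{proof} (Theorem \ref{T1} (ii),(iii))
By (i) the non-amenable factor $N$ embeds into $L(\F_\infty)\subset L(\F_2)$. Hence it is Connes embeddable and $h(N)>0$ by (C). Together with Lemma \ref{L8} this proves (ii). The formula $h(N^t)=t^{-2}h(N)$ and Lemma \ref{L10} give (iii).
\end{proof}

\section{The Fox Jacobian of a move}

\subsection{Derivations}\label{SS3.1}
For a tracial von Neumann algebra $M$ we regard $M\,\bar{\otimes}\,M^{\op}$ as an $M$-bimodule by $a\cdot\Psi\cdot b:=(a\otimes b)\Psi$. The second leg of a tensor is always multiplied in the opposite order. We write $(a\otimes b)\#T:=aTb$. For $\xi$ in a group algebra we put
$$
\Ad(\xi):=\sum_g\xi(g)\,g\otimes g^{-1},\qquad \xi\cdot T:=\Ad(\xi)\#T .
$$
The map $\Ad$ extends to a trace-preserving embedding of the group von Neumann algebra.

Let $\Gamma$ be a marked group and $p_H:=|H|^{-1}\sum_{h\in H}h$. For an active letter $z$, the Fox derivative $D_z:\Gamma\to\mathbb{R}[\Gamma]$ is defined by the rules
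$$
D_z(gg')=D_z(g)+gD_z(g'),\qquad D_z(z)=p_H,
$$
and $D_z=0$ on $K$ and on the other letters. It gives a derivation on $\mathbb{C}[\Gamma]$, namely
$$
\partial_z(g):=(1\otimes g)\Ad(D_z(g))=\sum_{f\in\Gamma}D_z(g)(f)\,f\otimes f^{-1}g .
$$
The edges of type $z$ in the Cayley tree of $\F(\mathcal{X})$ are indexed by $\Gamma/H$. The element $D_z(g)$ is the sum of $\pm fp_H$ over those edges $fH$ which are crossed by the reduced word of $g$. Moreover, the $\partial_z(g)$ are orthogonal for distinct $g$. Hence
\begin{equation}\label{Eq9}
\|y\|_\partial^2=|H|\sum_z\|\partial_zy\|_2^2,\qquad y\in\mathbb{C}[\Gamma].
\end{equation}
The element $-\partial_z(y^*)$ is the image of $\partial_zy$ under the conjugate-linear automorphism $a\otimes b\mapsto b^*\otimes a^*$. Therefore $\|\partial_z(y^*)\|=\|\partial_zy\|$.

From now on we fix a move $\Gamma\to\Gamma'$. Let $\Sigma\subset\Gamma'$ be the subgroup generated by $\mathfrak{S}_3\times B$ and $b_1,\dots,b_n,s$. It is a marked group with finite group $\mathfrak{S}_3\times B$ and subgroup $H_0$. We write $D_z^0$ and $\partial_z^0$ for its derivatives, and $p:=p_{H_0}$. The subgroups $\Sigma$ and $H$ commute and intersect trivially. Thus, with $P_H:=\Ad(p_H)$, the derivatives of $\Gamma'$ satisfy $\partial_zy=(\partial_z^0y)P_H$ for $y\in\mathbb{C}[\Sigma]$.

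\subsection{Estimates on the Jacobian}
For $\nu\in B_j$ let $g_\nu$ be the ordered product of the $t_{\nu'}$ with $\nu'\in B_j$ and $\nu'<\nu$, and put $a_\nu:=g_\nu s_\nu$. The \emph{Fox Jacobian} is the $m\times n$ matrix $A$ over $\mathbb{R}[\Sigma]$ given by
$$
A_{jk}:=D^0_{b_k}(w_j)=\sum_{\nu\in B_{jk}}a_\nu p .
$$
We use the following consequence of the Haagerup--Pisier inequality \cite{HP}: for free Haar unitaries $u_1,\dots,u_r$ and arbitrary operators $T_1,\dots,T_r$,
\begin{equation}\label{Eq10}
\Big\|\sum_lu_l\otimes T_l\Big\|\leq2\sqrt{r}\,\max_l\|T_l\|.
\end{equation}

\begin{lemma}\label{L11}
One has $AA^*\geq\ell/(16n)$. Moreover, $\|A_{jk}\|\leq2\sqrt{\ell}$ and $\|\partial_z^0A_{jk}\|\leq12\sqrt{n}\,\ell$ for all $j,k$ and every active letter $z$ of $\Gamma'$.
\end{lemma}
\begin{proof}
The elements $hs_\nu h^{-1}$, with $h\in H_0$ and $\nu\in B$, are distinct basis elements, since $\zeta^{-1}\sigma\zeta\neq\sigma$. The element $ha_\nu h^{-1}$ equals $hs_\nu h^{-1}$ multiplied on the left by a word in the $b_k$ and the $hs_{\nu'}h^{-1}$ with $\nu'<\nu$. Hence the $ha_\nu h^{-1}$ form a free family. In particular, $\|A_{jk}\|\leq2\sqrt{\ell}$.

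For the lower bound we may work in the regular representation of the subgroup $\F(\{ha_\nu h^{-1}\})\rtimes H_0$. Let $e_\nu^{\pm}$ be the projection onto the span of the elements whose free part begins with $a_\nu^{\pm1}$. Then $a_\nu^{-1}(1-e_\nu^+)=e_\nu^-a_\nu^{-1}$. For $\eta=(\eta_j)_{j\leq m}$ we can thus write $A^*\eta=\eta'+\eta''$, where
$$
\eta'_k=\sum_j\sum_{\nu\in B_{jk}}p\,a_\nu^{-1}e_\nu^+\eta_j,\qquad
\eta''_k=\sum_j\sum_{\nu\in B_{jk}}p\,e_\nu^-a_\nu^{-1}\eta_j .
$$
Each sum has $m\ell$ terms, and the $e_\nu^+$ are mutually orthogonal. The Cauchy--Schwarz inequality gives $\|\eta'\|^2\leq m\ell\|\eta\|^2$. The projections $he_\nu^-h^{-1}$ are also mutually orthogonal. Hence, by Eq.\eqref{Eq2} and $\ell\geq2$,
$$
\|\eta''\|^2=\frac{1}{|H_0|}\sum_j\sum_{\nu\in B_j}\|(1-e_\nu^+)\eta_j\|^2\geq\frac{n\ell-1}{|H_0|}\|\eta\|^2\geq\Big(m+\frac12\Big)\ell\,\|\eta\|^2 .
$$
Since $\sqrt{m+1/2}-\sqrt{m}\geq1/(4\sqrt{n})$, we get $AA^*\geq\ell/(16n)$.

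It remains to estimate $\partial_z^0A_{jk}$. For $\nu\in B_j$, with $\nu'$ running over $B_j$, the cocycle rule gives
$$
D^0_{b_l}(a_\nu)=\sum_{\nu'<\nu,\ \nu'\in B_{jl}}a_{\nu'}p,\qquad
D^0_s(a_\nu)=\Big(\sum_{\nu'\leq\nu}g_{\nu'}\nu'-\sum_{\nu'<\nu}g_{\nu'}t_{\nu'}\nu'\Big)\zeta p .
$$
The elements $\beta t_{\nu'}\beta^{-1}$, with $\beta,\nu'\in B$, are distinct members of the free set in Eq.\eqref{Eq7}. So the $t_{\nu'}$ and $B$ generate the free product $\F(\{t_{\nu'}\})*B$. The $g_{\nu'}t_{\nu'}$, $\nu'\in B_j$, form a basis of the group generated by the $t_{\nu'}$, $\nu'\in B_j$. Consequently $(g_{\nu'}t_{\nu'}\nu')_{\nu'}$ is a free family, and so is $(g_{\nu'}\nu')_{\nu'}$ once its first member is removed.

Now $\partial_z^0A_{jk}=(1\otimes p)\sum_{\nu\in B_{jk}}(1\otimes a_\nu)\Ad(D_z^0(a_\nu))$. Up to contractions on the left and on the right, this is a sum of at most two expressions
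$$
\pm\sum_{\nu'}f_{\nu'}\otimes\Big(f_{\nu'}^{-1}\sum_{\nu\in B(\nu')}a_\nu\Big),\qquad B(\nu')\subset B_{jk}.
$$
Here $(f_{\nu'})$ has at most $n\ell$ members and is free after at most one of them is removed. By Eq.\eqref{Eq10}, each such expression has norm at most $(2\sqrt{n\ell}+1)\cdot2\sqrt{\ell}\leq6\sqrt{n}\,\ell$.
\end{proof}

Let $\chi:\Gamma'\to\mathbb{Z}$ be the homomorphism that sends $s$ to $1$ and vanishes on $K'$ and on the other letters. Then $\chi(a_\nu)=1$, while $\chi$ vanishes on $\iota(\Gamma)$.

\begin{lemma}\label{L12}
For every $\varepsilon'>0$ there is an $n\times m$ matrix $\xi$ over $\mathbb{R}[\Sigma]$, with entries supported in $\chi^{-1}(-1)$, such that $p\xi=\xi$ and
$$
\|1-A\xi\|\leq\varepsilon',\qquad\|\xi\|\leq4\sqrt{n/\ell},\qquad\|\partial_z^0\xi_{kj}\|\leq C_1n^9
$$
for all $k,j,z$. Here $C_1:=9\cdot64^2$.
\end{lemma}
\begin{proof}
Put $\hat{A}:=A/(2n\sqrt{\ell})$, $R:=1-\hat{A}\hat{A}^*$ and $\lambda:=1/(64n^3)$. By Lemma \ref{L11} we have $\|\hat{A}\|\leq1$ and $0\leq R\leq1-\lambda$. Define
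$$
\xi:=\frac{1}{2n\sqrt{\ell}}\sum_{r=0}^{r_0-1}\hat{A}^*R^r
$$
with $r_0$ large. Then $A\xi=1-R^{r_0}$, $p\xi=\xi$ and $\xi^*\xi\leq(AA^*)^{-1}\leq16n/\ell$. The assertion on the support holds because the entries of $A$ are supported in $\chi^{-1}(1)$.

For a matrix $X$ let $\|X\|'$ be the largest norm of $\partial_z^0$ applied to an entry. For matrices with at most $n$ rows and columns, the Leibniz rule gives
$$
\|X_1\cdots X_r\|'\leq n^2\sum_l\|X_l\|'\prod_{l'\neq l}\|X_{l'}\|.
$$
We have $\|\hat{A}^*\|'=\|\hat{A}\|'\leq6\sqrt{\ell}$, and so $\|R\|'\leq12n^2\sqrt{\ell}$. Hence
$$
\|\xi\|'\leq\frac{n}{2}\sum_{r\geq0}\big(6(1-\lambda)^r+12n^2r(1-\lambda)^{r-1}\big)\leq9n^3\lambda^{-2}=C_1n^9.\qedhere
$$
\end{proof}

\section{A proof of Proposition \ref{P6}}

\subsection{The vector field}
We keep the notation of \S3 and put $M':=L(\Gamma')$. Write $c_j=\exp(\ii S_j)$, where $S_j=S_j^*$ is uniformly distributed on $[-\pi,\pi]$. Thus $\tau(S_j)=0$, $\|S_j\|=\pi$ and $\|S_j\|_2^2=\pi^2/3<4$. Let $\Gamma^\circ\subset\Gamma'$ be generated by $K'$ and the letters other than $c_1,\dots,c_m$. Put $S_j^g:=gS_jg^{-1}$. Then $M'=P\rtimes\Gamma^\circ$, where $P$ is the free product of the algebras $W^*(S_j^g)$ over $j\leq m$ and $gH\in\Gamma^\circ/H$.

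Let $\mathcal{A}\supset\mathbb{C}[\Gamma']$ be the $*$-algebra generated by $\Gamma^\circ$ and the $W^*(S_j)$. It is the algebraic crossed product of the corresponding algebraic free product. Each $\partial_z$ extends to a derivation on $\mathcal{A}$ vanishing on the $W^*(S_j)$. Eq.\eqref{Eq9} for $\Gamma'$ remains true on $\mathcal{A}$. To see this, approximate the factors from $W^*(S_j)$ strongly by bounded sequences of polynomials in $c_j^{\pm1}$.

Fix $\varepsilon'>0$, take $\xi$ from Lemma \ref{L12}, and define
$$
v_k:=\sum_{j=1}^m\xi_{kj}\cdot S_j\qquad(1\leq k\leq n).
$$
These elements are self-adjoint. They commute with $H'$, because $p\xi=\xi$ and $H$ commutes with $\Sigma$ and with the $S_j$.

\begin{lemma}\label{L13}
For $\eta\in\mathbb{C}[\Sigma]$ one has $\|\partial_z(\eta\cdot S_j)\|\leq4\pi\|\partial_z^0\eta\|$. Consequently, the matrix $(\partial_zv_k)_{k,z}$ has norm at most $C_0n^{11}$, where $C_0:=8\pi C_1$.
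\end{lemma}
\begin{proof}
Write $S=S_j$. Since $\Sigma\cap H=\{1\}$, the element $S$ is free from $L(\Sigma)$. Put
$$
T_g:=\eta(g)D_z^0(g),\qquad W:=\sum_gS^gT_g\in W^*(S)\star L(\Sigma).
$$
The Leibniz rule gives $\partial_z(S^g)=(1\otimes S^g-S^g\otimes1)\Ad(D_z^0(g))P_H$. Hence $\partial_z(\eta\cdot S)=(\pi_2(W)-\pi_1(W))P_H$. Here $\pi_1,\pi_2$ are the trace-preserving $*$-homomorphisms which send $f\in\Sigma$ to $f\otimes f^{-1}$, and send $S$ to $S\otimes1$ and $1\otimes S$, respectively. So it suffices to show that $\|W\|\leq2\pi\|\partial_z^0\eta\|$.

In $L^2(W^*(S)\star L(\Sigma))$ let $e$ be the projection onto the span of the reduced words beginning with a letter from $W^*(S)$. The projections $e_g:=geg^{-1}$, $g\in\Sigma$, are mutually orthogonal, and $S^g=e_gS^g+(1-e_g)S^ge_g$. With $T'_u:=\sum_fT_{fu}(f)f$ for $u\in\Sigma$, we get
$$
W=\sum_ge_gS^gT_g+\sum_uT'_u(1-e_u)S^ue_u .
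$$
Therefore $\|W\|\leq\pi\|\sum_gT_g^*T_g\|^{1/2}+\pi\|\sum_uT'_uT_u'^*\|^{1/2}$.

Now $\partial_z^0\eta=\sum_{g,f}T_g(f)f\otimes f^{-1}g=\sum_uT'_u\otimes u$. Applying $\mathrm{id}\otimes\tau$ to $(\partial_z^0\eta)(\partial_z^0\eta)^*$ shows that $\|\sum_uT'_uT_u'^*\|\leq\|\partial_z^0\eta\|^2$. For $\phi\in\ell^2(\Sigma)$, the operator $\partial_z^0\eta$ sends the vector $\sum_x\phi(x)\,x\otimes x^{-1}$ to $\sum_{g,x}(T_g\phi)(x)\,x\otimes x^{-1}g$. The latter has squared norm $\sum_g\|T_g\phi\|^2$, so $\|\sum_gT_g^*T_g\|\leq\|\partial_z^0\eta\|^2$ as well.

Finally, $(\partial_zv_k)$ is an $n\times(n+1)$ matrix whose entries have norm at most $4\pi mC_1n^9$.
\end{proof}

\subsection{The flow}
Let $\omega$ be the $1$-cocycle of $\Gamma^\circ$, with values in the real span of the $S_j^g$, such that $\omega(b_k)=v_k$ and $\omega=0$ on $K'$ and on the other letters. It exists because $v_k$ is $H'$-invariant. For $g\in\Gamma^\circ$ and $x\in W^*(S_j^g)$ put
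$$
\delta(g):=\ii\,\omega(g)g,\qquad\delta(x):=\ii\,[\omega(g),x].
$$
By the cocycle identity these formulas define a $*$-derivation $\delta$ of $\mathcal{A}$. It vanishes on $K'$ and on the $W^*(S_j)$. The flow in the next lemma is a variant of the one in \cite{OA}. The point is the estimate, which depends on neither $\ell$ nor $\varepsilon'$.

\begin{lemma}\label{L14}
There is a one-parameter group $(\alpha_t)$ of trace-preserving automorphisms of $M'$ such that $\frac{d}{dt}\alpha_t(y)=\alpha_t(\delta y)$ in $L^2$ for $y\in\mathcal{A}$. It satisfies
$$
\|\alpha_t(y)\|_\partial\leq\exp(C_0n^{11}|t|)\,\|y\|_\partial\qquad(y\in M',\ t\in\mathbb{R}).
$$
\end{lemma}
\begin{proof}
We first show that $\tau\circ\delta=0$. Since $\delta$ maps $\mathcal{A}\cap Pg$ into $Pg$, it suffices to consider $x\in\mathcal{A}\cap P$. On such an element $\delta$ acts as a finite linear combination of derivations of the following kind: $\ii[S_{j'}^{g'},\,\cdot\,]$ on one free component of $P$, and $0$ on all the others. Conjugating one component by $\exp(\ii tS_{j'}^{g'})$ preserves freeness, and hence the trace. So each of these derivations is annihilated by $\tau$.

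Call a product of $r$ factors a \emph{monomial of length $r$} if each factor is a letter of $\Gamma^\circ$ or its inverse, an element of $K'$, or a contraction in some $W^*(S_j)$. There are constants $C,r_1\geq1$ such that $\delta$ sends such a monomial to a linear combination of monomials of length at most $r+r_1$, the sum of the absolute values of the coefficients being at most $Cr$. A monomial has norm at most $1$, and its image under $\partial_z$ has norm at most its length. It follows that for every $y\in\mathcal{A}$ the series $\sum_lt^l\delta^l(y)/l!$ converges for $|t|<t_0:=1/(Cr_1)$, both in the operator norm and in $\|\cdot\|_\partial$. The same holds for its $t$-derivative.

By Nelson's analytic vector theorem \cite{Ne}, the closure of the skew-symmetric operator $\delta$ generates a unitary group $(\alpha_t)$ on $L^2(M')$. For $|t|<t_0$ it is given on $\mathcal{A}$ by the above series, so it is a trace-preserving $*$-homomorphism there. Hence $(\alpha_t)$ is a group of trace-preserving automorphisms of $M'$.

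Put $\tilde{\delta}:=\delta\otimes1+1\otimes\delta$ and $P_{H'}:=\Ad(p_{H'})$. We claim that for $y\in\mathcal{A}$,
\begin{equation}\label{Eq11}
\partial_z(\delta y)-\tilde{\delta}(\partial_zy)=\sum_k(\partial_{b_k}y)\,J_{kz},
\end{equation}
where $J_{kz}:=\ii\,\partial_zv_k$ for $z\neq b_k$, and
$$
J_{k,b_k}:=\ii\,\partial_{b_k}v_k+\ii\,(v_k\otimes1-1\otimes v_k)P_{H'} .
$$
Both sides of Eq.\eqref{Eq11} are derivations in $y$. They vanish on $K'$, on the $W^*(S_j)$, and on the letters other than $b_1,\dots,b_n$. On $b_k$ both equal $(1\otimes b_k)J_{kz}$. Here we use $\partial_{b_k}b_k=(1\otimes b_k)P_{H'}$ and $P_{H'}J_{kz}=J_{kz}$, the latter because $v_k$ commutes with $H'$. This proves the claim.

The operator $\tilde{\delta}$ is skew-symmetric. So is right multiplication by $\ii(v_k\otimes1-1\otimes v_k)P_{H'}$. Thus Eq.\eqref{Eq11} and Lemma \ref{L13} give
$$
\Big|\mathrm{Re}\sum_z\langle\partial_z(\delta y),\partial_zy\rangle\Big|\leq C_0n^{11}\sum_z\|\partial_zy\|_2^2,\qquad y\in\mathcal{A}.
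$$
Apply this to the partial sums of the series and pass to the limit. By Eq.\eqref{Eq9} we obtain
$$
\Big|\frac{d}{dt}\|\alpha_t(y)\|_\partial^2\Big|\leq2C_0n^{11}\|\alpha_t(y)\|_\partial^2\qquad(y\in\mathcal{A},\ |t|<t_0).
$$
This proves the estimate for such $y$ and $t$. It extends to every $y\in M'$ by truncating the Fourier series and using Fatou's lemma. The group law then extends it to every $t$.
\end{proof}

\subsection{Comparison of the two embeddings}
Define $\mu_t:L(\Gamma)\to M'$ by $\mu_t(z_j):=\exp(\ii tS_j)w_j$ for $j\leq m$, and $\mu_t=\iota$ on $K$ and on the other letters. Note that $\exp(\ii tS_j)w_j$ is a Haar unitary in $W^*(c_j,w_j)$ which commutes with $H$. By Lemma \ref{L5} (i), $\mu_t$ is therefore a trace-preserving embedding. Clearly $\mu_0=\iota$ and $\mu_1=\mu$.

\begin{lemma}\label{L15}
Let $y\in\mathbb{C}[\Gamma]$ and $C_y:=\sum_g|g|\,|\hat{y}(g)|$. Then $\|\alpha_{-1}(\mu(y))-\iota(y)\|_2$ is at most $2\varepsilon'C_y$ if the move is splitting, and at most $2\varepsilon'C_y+8\sqrt{n/\ell}\,\|y\|_\partial$ if it is reducing.
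\end{lemma}
\begin{proof}
We have $\mu_t(y)\in\mathcal{A}$ and
$$
\frac{d}{dt}\alpha_{-t}(\mu_t(y))=-\alpha_{-t}(E_t(y)),\qquad E_t(y):=\delta(\mu_t(y))-\frac{d}{dt}\mu_t(y).
$$
So it suffices to bound $\|E_t(y)\|_2$ for $0\leq t\leq1$. The map $E_t$ is a derivation along $\mu_t$, and it vanishes on $K$ and on the inert letters. For $j\leq m$ we have $E_t(z_j)=\ii\,r_j\,\mu_t(z_j)$, where
$$
r_j:=\exp(\ii tS_j)\,(\omega(w_j)-S_j)\,\exp(-\ii tS_j).
$$
For a reducing move we also have $E_t(b_k)=\ii\,v_kb_k$. The elements $r_j$ and $v_k$ commute with $H$. Hence, with the derivatives of $\Gamma$,
\begin{equation}\label{Eq12}
E_t(y)=\ii\sum_{j\leq m}(\mu_t\otimes\mu_t)(\partial_{z_j}y)\#r_j+\ii\sum_{k\leq n}\Psi_k\#v_k,\qquad\Psi_k:=(\mu_t\otimes\mu_t)(\partial_{b_k}y).
\end{equation}
The second sum is absent for a splitting move.

We have $\omega(w_j)=\sum_kA_{jk}\cdot v_k=\sum_{j'}(A\xi)_{jj'}\cdot S_{j'}$. The $S_{j'}^g$, $g\in\Sigma$, are mutually orthogonal, so $\|r_j\|_2\leq2\|1-A\xi\|\leq2\varepsilon'$. The first sum in Eq.\eqref{Eq12} thus has $\|\cdot\|_2$-norm at most $2\varepsilon'C_y$.

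For the second sum we use the support condition on $\xi$. Let $\Gamma^\chi:=\Gamma^\circ\cap\ker\chi$, and let $P^\chi\subset P$ be generated by the $S_j^f$ with $f\in\Gamma^\chi$. Let $\mathcal{B}$ be the linear span of $P^\chi\,\Gamma^\chi$. Then $\mu_t(\mathbb{C}[\Gamma])\subset\mathcal{B}$. We claim that for $\Psi,\Psi'$ in the algebraic tensor product $\mathcal{B}\otimes\mathcal{B}^{\op}$, and $g,g'\in\Gamma^\circ$ with $\chi(g)=\chi(g')=-1$,
\begin{equation}\label{Eq13}
\langle\Psi\#S_j^g,\Psi'\#S_{j'}^{g'}\rangle=\delta_{jj'}\,\frac{\pi^2}{3}\sum_{h\in H}\langle\Psi\Ad(gh),\Psi'\Ad(g')\rangle .
\end{equation}
It suffices to take $\Psi=af\otimes f^{-1}bf_1$ with $a,b\in P^\chi$ and $f,f_1\in\Gamma^\chi$, and similarly for $\Psi'$. Then $\Psi\#S_j^g=aS_j^{fg}bf_1$. Since $\chi(fg)=\chi(f'g')=-1$, the free components of $P$ containing $S_j^{fg}$ and $S_{j'}^{f'g'}$ are not among those generating $P^\chi$. Therefore both sides of Eq.\eqref{Eq13} equal $\frac{\pi^2}{3}\langle a,a'\rangle\langle bf_1,b'f_1'\rangle$ if $j=j'$ and $fgH=f'g'H$, and both vanish otherwise.

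By Eq.\eqref{Eq13}, Eq.\eqref{Eq9} and Lemma \ref{L12},
\begin{align*}
\Big\|\sum_k\Psi_k\#v_k\Big\|_2^2
&=\frac{\pi^2}{3}|H|\sum_j\Big\|\sum_k\Psi_k\Ad(\xi_{kj})P_H\Big\|_2^2\\
&\leq4\|\xi\|^2\,|H|\sum_k\|\partial_{b_k}y\|_2^2\leq\frac{64n}{\ell}\,\|y\|_\partial^2 .\qedhere
\end{align*}
\end{proof}

\begin{proof} (Proposition \ref{P6})
For each $y\in F$ choose a finite truncation $y'$ of its Fourier series with $\|y-y'\|_2\leq\varepsilon/4$. Then $\|y'\|_\partial\leq\|y\|_\partial$. Choose $\varepsilon'>0$ so that $2\varepsilon'C_{y'}\leq\varepsilon/2$ for all these $y'$. Let $\alpha:=\alpha_{-1}$ for the corresponding flow. It is the identity on $K'$, because $\delta$ vanishes there. Assertion (i) follows from Eq.\eqref{Eq6} and Lemma \ref{L14}. Assertion (ii) follows from Lemma \ref{L15} applied to $y'$, since $\theta$ and $\iota$ are isometric for $\|\cdot\|_2$.
\end{proof}

\end{document}
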